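\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}\numberwithin{theorem}{section}
\def\R{\mathbb R}
\def\S{\mathbb S}
\def\na{\nabla}
\def\Si{\Sigma}
\def\G{\Gamma}
\def\la{\lambda}
\def\r{\rho}
\def\p{\partial}
\def\L{\mathcal L}
\def\tr{\operatorname{tr}}

\begin{document}

\title[Sharp first eigenvalues]{Sharp first eigenvalues for minimal surfaces and self-shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Yau's first eigenvalue conjecture for closed embedded minimal surfaces in $\S^3$, of arbitrary genus, which have a reflection symmetry with halves of genus zero. The proof rests on a converse to Courant's nodal domain theorem, which we derive from Minkowski's inequality for mixed volumes. It also shows that embedded free boundary minimal surfaces of genus zero in the ball have first Steklov eigenvalue one, so that the critical catenoid is the only such annulus. For self-shrinkers, we show in every dimension that the sharp value $\la_1=\frac12$ survives desingularization with hyperplanes.
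\end{abstract}

\maketitle

\section{Introduction}

Let $X:M^n\to\R^{n+1}$ be a properly embedded hypersurface with mean curvature vector $H$. It is a \emph{self-shrinker} if
\begin{equation}\label{shr}
H=-\frac{X^N}2,
\end{equation}
where $X^N$ is the normal part of $X$. The operator $\L=\Delta-\frac12\langle X,\na\cdot\rangle$ is then self-adjoint for the weight $\r=e^{-|X|^2/4}$, and the coordinate functions are eigenfunctions with eigenvalue $\frac12$. Ding and Xin \cite{DX} proved that the first positive eigenvalue satisfies $\frac14\le\la_1\le\frac12$ when $M$ is compact. Brendle and Tsiamis \cite{BT} removed the compactness assumption.

The model for these results is a conjecture of Yau \cite{Y}: a closed embedded minimal hypersurface of $\S^{n+1}$ has $\la_1=n$. Kusner and Wang \cite{KW} conjectured further that the coordinate functions span the first eigenspace. Choi and Wang \cite{CW} proved $\la_1\ge n/2$, and there are refinements depending on the curvature \cite{DSS,Z1}.

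The sharp value is known for isoparametric hypersurfaces \cite{TY}, and more generally for constant scalar curvature \cite{Ch}. In $\S^3$ it is known for particular families with large symmetry groups or coming from gluing constructions \cite{CS,KM,KaM,Pi}; see \cite[Remark 1.8]{Z2} for a recent list. Our first theorem needs only one reflection and a topological condition.

\begin{theorem}\label{yau}
Let $\Si$ be a closed embedded minimal surface in $\S^3$, invariant under the reflection in a great sphere $E\ne\Si$. Suppose that the components of $\Si\setminus E$ have genus zero. Then $\la_1(\Si)=2$, and the first eigenspace is spanned by the coordinate functions. Moreover $\mathrm{Area}(\Si)<8\pi$.
\end{theorem}

If $\Si$ has genus $g$, the hypothesis says that $\Si\cap E$ consists of $g+1$ circles. It holds for every symmetric doubling of the equator, whatever the number, size and position of the necks. Examples are Lawson's surfaces $\xi_{g,1}$ and the doublings of the equator in \cite{Ka,KaM,KKMS}.

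Fraser and Li \cite{FL} stated the corresponding conjecture in the unit ball $B^3$: an embedded free boundary minimal surface has first Steklov eigenvalue $\sigma_1=1$. They also conjectured that the critical catenoid is the only embedded annulus. Kusner and McGrath \cite{KM} proved this under antipodal symmetry. Here our method needs no symmetry.

\begin{theorem}\label{steklov}
Let $\Si$ be a compact connected embedded free boundary minimal surface of genus zero in $B^3$. Then $\sigma_1(\Si)=1$, and the first eigenspace is spanned by the coordinate functions. If $\Si$ is an annulus, it is congruent to the critical catenoid.
\end{theorem}

Both theorems come from Theorem \ref{planar}. On a surface of genus zero, three independent eigenfunctions whose linear combinations all have at most two nodal domains must be first eigenfunctions.

Several ingredients are due to others. Hilbert read Minkowski's inequality as a spectral statement; see \cite{SvH} for a modern account. Discrete relatives of Theorem \ref{planar} appear in the work of Lov\'asz \cite{Lo} and Izmestiev \cite{Iz} on the Colin de Verdi\`ere number. The nodal argument is Cheng's \cite{Cg}. The passage from a two-piece property to a radial graph occurs in \cite{Br,KM,MZ}. Our step is to push the Dirichlet form forward by this radial projection, where it becomes a mixed volume.

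We now return to self-shrinkers. Call $M$ \emph{spectrally sharp} if $\la_1=\frac12$ and the coordinate functions span the first eigenspace. The round sphere is an example.

\begin{theorem}\label{shrinker}
Let $M_0\subset\R^{n+1}$ be a compact embedded spectrally sharp self-shrinker, and let $P_1,\dots,P_k$ be hyperplanes through the origin. Assume that at each point of
$$V=M_0\cup P_1\cup\dots\cup P_k$$
the normals of the hypersurfaces passing through it are linearly independent. If complete properly embedded self-shrinkers $M_j$ converge as varifolds to $V$ with multiplicity one, then $M_j$ is spectrally sharp for all large $j$.
\end{theorem}

The non-compact self-shrinkers of Kapouleas--Kleene--M{\o}ller \cite{KKM} and Nguyen \cite{Ng} converge in this way to the union of the sphere and a plane. So they have $\la_1=\frac12$, with multiplicity three, when their genus is large. The main tool for Theorem \ref{shrinker} is Huisken's monotonicity formula \cite{Hu}.

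\begin{remark}
We do not prove Yau's conjecture, or its analogue for self-shrinkers, in general. We know of no earlier proof of Theorems \ref{yau} and \ref{steklov}. The free boundary problem is very active, however, and we cannot exclude that the genus zero case has been settled independently.
\end{remark}

Throughout, a \emph{nodal domain} of $f$ is a component of $\{f\neq0\}$, and a \emph{linear function} is the restriction of a homogeneous linear function on the ambient Euclidean space. We write $Q(f)=Q(f,f)$ for a symmetric bilinear form $Q$. We denote by $g_0$ the metric of $\S^2$ and by $\eta$ the outward conormal.

\section{Minkowski's Inequality and the First Eigenvalue}

For smooth functions $h_1,h_2,h_3$ on $\S^2$, put $D^2h_i=\na^2h_i+h_ig_0$ and
$$\mathcal V(h_1,h_2,h_3)=\frac16\int_{\S^2}h_1\big(\tr D^2h_2\,\tr D^2h_3-\langle D^2h_2,D^2h_3\rangle\big).$$
If $D^2h_i>0$, then $h_i$ is the support function of a convex body. If this holds for all $i$, then $\mathcal V$ is the mixed volume, and Minkowski's quadratic inequality \cite[Chapter 7]{Sc} states that
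\begin{equation}\label{mink}
\mathcal V(h_1,h_2,h_3)^2\ge\mathcal V(h_1,h_1,h_3)\,\mathcal V(h_2,h_2,h_3).
\end{equation}

\begin{lemma}\label{tensor}
Let $T\ne0$ be a finite measure on $\S^2$ with values in nonnegative symmetric $2$-tensors, and let $m=\tr T$. Suppose that $\int\langle T,\na Y\rangle=0$ for every smooth vector field $Y$. Then for every $\psi\in C^\infty(\S^2)$,
\begin{equation}\label{poinc}
\int T(\na\psi,\na\psi)\ \ge\ \int\psi^2dm-\frac{(\int\psi\,dm)^2}{m(\S^2)}.
\end{equation}
\end{lemma}

\begin{proof}
Average the rotations of $T$ against a smooth approximate identity on $SO(3)$, and add $\epsilon g_0$. The resulting tensors are smooth, positive definite and divergence free, and they converge weakly to $T$. So we may assume that $T$ has these three properties.

Set $B=(\tr T)g_0-T>0$. In dimension two, $\operatorname{div}T=0$ is equivalent to the Codazzi equation for $B$. Regard $B$ as an $\R^3$-valued one-form. Its exterior derivative has no tangential part by the Codazzi equation, and no normal part since $B$ is symmetric. Hence $B=d\xi$ for some $\xi:\S^2\to\R^3$. The function $h(x)=\langle\xi(x),x\rangle$ satisfies $\na h=\xi-hx$ and $D^2h=B$. Since $(\tr B)g_0-B=T$, integration by parts gives
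$$6\,\mathcal V(\psi_1,\psi_2,h)=\int\psi_1\langle T,D^2\psi_2\rangle=\int\psi_1\psi_2\,dm-\int T(\na\psi_1,\na\psi_2).$$
Apply \eqref{mink} to $h_1=\psi+C$, $h_2=1$, $h_3=h$, with $C$ so large that $D^2h_1>0$. The difference of the two sides does not depend on $C$, and we obtain \eqref{poinc}.
\end{proof}

Let $S$ be a compact connected Riemannian surface with boundary, and let $q,\sigma$ be constants. On $H^1(S)$ consider
$$Q(f_1,f_2)=\int_S\big(\langle\na f_1,\na f_2\rangle-qf_1f_2\big)-\sigma\int_{\p S}f_1f_2 .$$
Its null space $\mathcal N$ consists of the solutions of
\begin{equation}\label{robin}
\Delta f+qf=0\ \ \text{in }S,\qquad \p_\eta f=\sigma f\ \ \text{on }\p S.
\end{equation}

\begin{lemma}\label{push}
Let $\Phi:S\to\R^3\setminus\{0\}$ have components in $\mathcal N$. Put $r=|\Phi|$ and $\phi=\Phi/r$, and suppose that $\phi$ is not constant. Then $Q(r)<0$. If $f=r\,(\psi\circ\phi)$ with $\psi\in C^\infty(\S^2)$, then
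\begin{equation}\label{lor}
Q(f)\ \ge\ -\frac{\big(\int_S fr|\na\phi|^2\big)^2}{\int_Sr^2|\na\phi|^2}.
\end{equation}
\end{lemma}

\begin{proof}
For any smooth $w$ we have $Q(rw)=\int r^2|\na w|^2+Q(r,rw^2)$. Since $|\na\Phi|^2=|\na r|^2+r^2|\na\phi|^2$,
$$0=\sum_iQ(\Phi_i,\Phi_iw^2)=Q(r,rw^2)+\int_Sr^2|\na\phi|^2w^2.$$
Hence
\begin{equation}\label{ground}
Q(rw)=\int_Sr^2\big(|\na w|^2-|\na\phi|^2w^2\big).
\end{equation}
Taking $w=1$ gives $Q(r)<0$.

Define a nonnegative tensor-valued measure $T$ on $\S^2$ by
$$\int\langle T,\omega\rangle=\int_Sr^2\tr_S(\phi^*\omega)$$
for continuous $2$-tensors $\omega$. Let $Y$ be a vector field on $\S^2$, and let $Z=Y\circ\phi:S\to\R^3$. As $\langle\phi,Z\rangle=0$,
$$0=\sum_iQ(\Phi_i,rZ_i)=\int_Sr^2\langle d\phi,dZ\rangle=\int\langle T,\na Y\rangle.$$
So Lemma \ref{tensor} applies, with $m=\phi_*(r^2|\na\phi|^2d\mu)$. By \eqref{ground}, $Q(f)=\int T(\na\psi,\na\psi)-\int\psi^2dm$, and \eqref{lor} follows.
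\end{proof}

Inequality \eqref{lor} concerns only functions that factor through $\phi$. We now show that in genus zero a nodal condition makes these functions dense.

\begin{theorem}\label{planar}
Let $S$ be orientable of genus zero, and real analytic up to the boundary. Suppose that $\mathcal N$ contains a three-dimensional subspace $W$ in which every nonzero function has at most two nodal domains. Then $Q$ has index one and $\mathcal N=W$.
\end{theorem}

\begin{proof}
\emph{Step 1: nodal sets.} A solution $f\ne0$ of \eqref{robin} is analytic and continues analytically across $\p S$. Let $f$ vanish to order $k$ at $p$. In a conformal coordinate $z=t+iy$ centered at $p$, the leading term of $f$ is a harmonic polynomial of degree $k$. If $p$ is an interior point, $2k$ nodal arcs leave $p$.

If $p\in\p S$, choose $z$ so that $S=\{y\ge0\}$. The boundary condition forces the leading term to be a multiple of $\operatorname{Re}z^k$. So $f|_{\p S}$ also vanishes to order $k$, and $k$ nodal arcs enter $S$ from $p$.

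Collapse each boundary circle to a point. We obtain a sphere, on which the nodal set is a finite graph whose faces correspond to the nodal domains. A collapsed circle on which $f$ has zeros is a vertex. Its degree is the number of those zeros counted with multiplicity, which is even. If the graph has $c$ components, Euler's formula shows that the number of faces is
$$1+c+\sum_v\big(\tfrac12\deg v-1\big).$$
If $f$ has at most two nodal domains, every vertex therefore has degree two. This means:
\begin{itemize}
\item[(a)] $f$ and $df$ have no common interior zero;
\item[(b)] $f$ has at most two zeros on each boundary circle, counted with multiplicity.
\end{itemize}

\emph{Step 2: the map to $\S^2$.} Let the components of $\Phi$ be a basis of $W$. By (a), at an interior point $p$ the map $f\mapsto(f(p),df(p))$ is injective on $W$, hence an isomorphism. So $\Phi(p)\ne0$, and $\phi=\Phi/|\Phi|$ is a local diffeomorphism at $p$.

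Let $p$ lie on a boundary circle $\G$. By (b), the map $f\mapsto(f,f_t,f_{tt})(p)$ is an isomorphism on $W$. So $\Phi(p)\ne0$, and $\phi|_\G$ is an immersion. Let $f_0,f_1,f_2\in W$ correspond to $(1,0,0)$, $(0,1,0)$, $(0,0,2)$. By (b) again, $f_2>0$ on $\G\setminus\{p\}$. Since $p$ is arbitrary, $\phi|_\G$ is injective, and through each point of $\phi(\G)$ passes a great circle with the curve on one side. The intersection $K_\G$ of the corresponding closed hemispheres is convex. It has interior points because $\Phi(\G)$ spans $\R^3$. Its boundary is a Jordan curve containing $\phi(\G)$, so it equals $\phi(\G)$.

Near $p$ put $a=f_1/f_0$ and $b=f_2/f_0$. These are the components of $\phi$ in a central projection chart of $\S^2$. The boundary condition gives $a_y=b_y=0$ along $\G$. Also $a_t(p)=1$, so $(a,y)$ are coordinates on $S$ near $p$, and $b=a^2-y^2$ up to terms of third order. Consequently
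$$b=b_0(a)-y^2m(a,y),\qquad m(0,0)=1,$$
with $b_0$ and $m$ smooth. In the coordinates $(a,s)$, where $s=y\sqrt m\ge0$, the map $\phi$ reads
\begin{equation}\label{fold}
(a,s)\longmapsto\big(a,\ b_0(a)-s^2\big).
\end{equation}
Since $K_\G$ lies in $\{b\ge0\}$, near $\phi(p)$ it is the set $\{b\ge b_0(a)\}$. Thus $\phi$ maps a half-neighborhood of $p$ homeomorphically onto the other side of $\p K_\G$.

Glue the disc $K_\G$ to $S$ along each $\G$ by means of $\phi$, and extend $\phi$ by the inclusions $K_\G\subset\S^2$. We get a local homeomorphism from a closed connected surface to $\S^2$. It is a covering map, hence a homeomorphism. In particular $\phi$ is injective on $S$.

\emph{Step 3: density.} We claim that the functions $\psi\circ\phi$ with $\psi\in C^\infty(\S^2)$ are dense in $H^1(S)$. Let $w\in C^\infty(S)$. By Step 2 and a partition of unity on $\S^2$, it suffices to approximate $(\chi\circ\phi)\,w$ when $\chi$ has small support. If this function is supported in the interior, it already has the required form. Otherwise use \eqref{fold}. The even extension of $w$ in $s$ is Lipschitz, so it is locally an $H^1$ limit of polynomials in $a$ and $s^2=b_0(a)-b$. Multiplying these by $\chi\circ\phi$ proves the claim.

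\emph{Step 4: conclusion.} By Step 3, inequality \eqref{lor} holds for all $f\in H^1(S)$. So $Q\ge0$ on a subspace of codimension one, while $Q(r)<0$. Hence the index is one. Every nonzero $f\in\mathcal N$ is now a second eigenfunction of the Robin problem, and has at most two nodal domains by Courant's theorem. By (a), $\dim\mathcal N\le3$.
\end{proof}

The nodal hypothesis is supplied by two known results. Ros \cite{Ro} proved that every great sphere divides a closed embedded minimal surface in $\S^3$, other than the sphere itself, into exactly two connected pieces. Lima and Menezes \cite{LM} proved the same for planes through the origin and compact embedded free boundary minimal surfaces in $B^3$.

\medskip
\noindent{\it\textbf{Proof of Theorem \ref{yau}}.}
We may assume that $E=\{x_4=0\}$ and that $\Si$ is not a great sphere. Then the four coordinate functions are independent on $\Si$. At a point of $\Si\cap E$ the tangent plane is invariant under the reflection. If it were tangent to $E$, then $\Si$ would locally be an invariant graph over $E$, and so would equal $E$ by analyticity. Hence $\Si$ meets $E$ orthogonally. The half $S=\Si\cap\{x_4\ge0\}$ is therefore an analytic surface with boundary. It has genus zero, and it is connected by Ros's theorem.

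Each eigenspace splits into odd and even functions. The odd ones are the Dirichlet eigenfunctions of $S$. Since $x_4$ is positive inside $S$, the lowest Dirichlet eigenvalue is $2$, and it is simple.

The even ones are the Neumann eigenfunctions of $S$. Take $q=2$, $\sigma=0$ and $W=\operatorname{span}\{x_1,x_2,x_3\}$. A nonzero $f\in W$ has two nodal domains on $\Si$. Folding $\Si$ onto $S$ shows that it has at most two on $S$. By Theorem \ref{planar}, the only Neumann eigenvalue below $2$ is $0$, and the eigenspace of $2$ is $W$. This proves the spectral assertions.

For the area we use Hersch's argument. Embed $S$ conformally in $\S^2$, and compose with a M\"obius transformation so that the resulting map $F$ has $\int_SF=0$. Then
$$2\,\mathrm{Area}(S)\le\int_S|\na F|^2=2\,\mathrm{Area}(F(S))<8\pi. \qquad\qed$$

\medskip
\noindent{\it\textbf{Proof of Theorem \ref{steklov}}.}
The statement is clear for a flat disc. Otherwise the coordinate functions span a three-dimensional space $W$ of solutions of \eqref{robin} with $q=0$ and $\sigma=1$. The surface is orientable, and it is analytic up to the boundary \cite{Le}. By \cite{LM}, Theorem \ref{planar} applies to $S=\Si$. The index of $Q$ is the number of Steklov eigenvalues below $1$. Hence $\sigma_1=1$, with eigenspace $W$.

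Fraser and Schoen \cite[Theorem 1.2]{FS} proved that a free boundary minimal annulus in the ball whose coordinate functions are first Steklov eigenfunctions is congruent to the critical catenoid. This gives the last assertion. \qed

\begin{remark}
A self-shrinker in $\R^3$ with a reflection symmetry has only two even coordinate functions, whereas Theorem \ref{planar} needs three. For this reason the next section uses a different argument.
\end{remark}

\section{The First Eigenvalue of Self-shrinkers}

For a self-shrinker $M$, put
$$Q_M(f_1,f_2)=\int_M\big(\langle\na f_1,\na f_2\rangle-\tfrac12f_1f_2\big)\r$$
on $H^1(M,\r)$. Linear functions lie in its null space. Let $P=\{x=0\}$ be a hyperplane transversal to $M$, where $x$ is a linear function with unit gradient. Define
$$t_M(f)=\int_{M\cap P}f\,|\na^Mx|\,\r .$$
Since $\L x=-x/2$, Green's formula gives
\begin{equation}\label{green}
\int_{M\cap\{x>0\}}x\,(\L f+\tfrac12f)\,\r=t_M(f),\qquad Q_M(|x|,f)=-2t_M(f).
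\end{equation}
In particular $t_M$ vanishes on linear functions, and $Q_M(|x|)=0$.

The functional $t_M$ also acts on functions on $P$. Let $\gamma=(4\pi)^{-n/2}\r\,dy$ be the Gaussian probability measure on $P$. Expand $f=\sum_mf_m$ in Hermite polynomials, so that $\L f_m=-\frac m2f_m$. With norms taken in $L^2(\gamma)$,
\begin{equation}\label{herm}
Q_P(f)=\tfrac12(4\pi)^{n/2}\Big(\sum_{m\ge2}(m-1)\|f_m\|^2-f_0^2\Big).
\end{equation}
So if $Q_P(f)\le0$ and $f$ is not linear, then the mean $f_0$ is nonzero.

\begin{lemma}\label{wall}
Let $f\in H^1(P,\r)$ be a function that is not linear and has $Q_P(f)\le0$.
\begin{itemize}
\item[(i)] If $M$ is a compact self-shrinker transversal to $P$, then $f_0\,t_M(f)>0$.
\item[(ii)] If $M\ne P$ is a hyperplane through the origin, then $f_0\,t_M(f)\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Regard $t=t_M$ as a measure on $M\cap P$. Let $t_m$ be the Hermite polynomial that represents $t$ on Hermite polynomials of degree $m$. By \eqref{green},
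$$t_1=0,\qquad t_0=t(1)=\tfrac12\int_Mx_+\r,$$
where $x_+=\max(x,0)$. Here $t_0>0$, because $\int_Mx\r=0$ and $M\not\subset P$. We shall prove
\begin{equation}\label{key}
\sum_{m\ge2}\frac{\|t_m\|^2}{m-1}<t_0^2 .
\end{equation}
Given this, \eqref{herm} and the Cauchy--Schwarz inequality yield $|t(f)-t_0f_0|<t_0|f_0|$, which proves (i).

For $y\in P$ and $s>0$, put $a=e^{-s/2}$, $\tau=1-a^2$ and
$$p_s(y,X)=\tau^{-n/2}\exp\Big(\frac{|X|^2}4-\frac{|X-ay|^2}{4\tau}\Big).$$
For $X\in P$ this is Mehler's kernel, so
$$\iint p_s\,dt\,dt=\sum_me^{-ms/2}\|t_m\|^2.$$
For $X\in M$ set $v=\frac X2-\frac{X-ay}{2\tau}$. Using $\L|X|^2=2n-|X|^2$ and $\L\langle X,y\rangle=-\frac12\langle X,y\rangle$, we find $(\p_s-\L)\log p_s=|v|^2$ and $\na\log p_s=v^T$. This gives Huisken's identity
$$(\p_s-\L)p_s=|v^N|^2p_s .$$
Define
$$I(s)=\int\!\!\int_Mx_+\,p_s\,\r\,d\mu\,dt(y),\qquad R(s)=\int\!\!\int_Mx_+|v^N|^2p_s\,\r\,d\mu\,dt(y).$$
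At a maximum point of $x$ on $M$ we have $y^N=0$ and $X^N\neq0$, so $v^N\ne0$. Hence $R(s)>0$. By \eqref{green},
\begin{equation}\label{mono}
\frac d{ds}\big(e^{s/2}I\big)=e^{s/2}\Big(t_0^2+\sum_{m\ge2}e^{-ms/2}\|t_m\|^2+R(s)\Big).
\end{equation}
As $s\to\infty$ we have $p_s=1+\frac a2\langle X,y\rangle+O(a^2)$ uniformly on compact sets. Since $t_1=0$, it follows that $I(s)=2t_0^2+O(e^{-s})$. Integrate \eqref{mono} from $\epsilon$ to $s$, and use $I(\epsilon)\ge0$. The terms $2t_0^2e^{s/2}$ cancel. Letting $s\to\infty$ and then $\epsilon\to0$, we obtain
$$2t_0^2\ge2\sum_{m\ge2}\frac{\|t_m\|^2}{m-1}+\int_0^\infty e^{s/2}R(s)\,ds,$$
which proves \eqref{key}.

(ii) Write $M=\{x'=0\}$, where $x'$ has unit gradient. Then $|\na^Mx|=|\na^Px'|$. So \eqref{green}, with the two hyperplanes exchanged, gives $t_M(f)=-\frac12Q_P(|x'|,f)$. The function $|x'|$ has positive mean on $P$, and $Q_P(|x'|)=0$. By \eqref{herm} and the Cauchy--Schwarz inequality, $f_0\,Q_P(|x'|,f)\le0$.
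\end{proof}

Let $V$ be as in Theorem \ref{shrinker}. Denote by $H^1(V)$ the space of functions which lie in $H^1(\cdot,\r)$ on each of $M_0,P_1,\dots,P_k$ and whose traces agree on the pairwise intersections. Put $Q_V=Q_{M_0}+\sum_iQ_{P_i}$.

\begin{lemma}\label{union}
Every two-dimensional subspace of $H^1(V)$ on which $Q_V\le0$ contains a nonzero linear function.
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=0$ the statement holds because $M_0$ is spectrally sharp. Assume it for $V$, and add a hyperplane $P=\{x=0\}$. Put $V'=V\cup P$ and $t=t_{M_0}+\sum_it_{P_i}$. We first show that
\begin{equation}\label{claim}
t(f)=0\ \text{ and }\ Q_{V'}(f)\le0\quad\Longrightarrow\quad f=\ell+c|x|
\end{equation}
for some linear function $\ell$ and some constant $c$.

Let $t(f)=0$. By Lemma \ref{wall}, $Q_P(f)\ge0$, with equality only if $f|_P$ is linear. By \eqref{green}, $Q_V(|x|)=Q_V(|x|,f)=0$. Apply the induction hypothesis to the span of $f$ and $|x|$. It gives $Q_V(f)\ge0$, with equality only if $f|_V=\ell+c|x|$.

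So under the hypotheses of \eqref{claim}, $f|_V=\ell+c|x|$ and $f|_P=\ell'$ is linear. The function $\ell-\ell'$ vanishes on $M_0\cap P$. If it were nonzero on $P$, then $|\ell-\ell'|$ would contradict Lemma \ref{wall}(i). This proves \eqref{claim}.

Now suppose that $Q_{V'}\le0$ on a two-dimensional space $U$ with no nonzero linear function. Choose $0\ne f\in U$ with $t(f)=0$. Then $f=\ell+c|x|$ with $c\ne0$, and $Q_{V'}(f)=0$. Since $Q_{V'}$ is semidefinite on $U$, every $w\in U$ satisfies
$$0=Q_{V'}(f,w)=-2c\,t(w).$$
So \eqref{claim} applies to all of $U$. As $U$ is two-dimensional, it contains a nonzero linear function, a contradiction.
\end{proof}

\noindent{\it\textbf{Proof of Theorem \ref{shrinker}}.}
The spectrum of $\L$ on $M_j$ is discrete \cite{CZ}. Suppose that the theorem fails along a subsequence. Then there are eigenfunctions $u_j$ on $M_j$, with eigenvalues at most $\frac12$, which are orthogonal to the constants and the linear functions and satisfy $\int u_j^2\r=1$.

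\emph{Step 1: passage to the limit.} Let $\mathcal S$ be the singular set of $V$. By Allard's theorem, $M_j\to V$ smoothly away from $\mathcal S$. By elliptic estimates, a subsequence of $u_j$ converges locally smoothly to a function $u$ on $V\setminus\mathcal S$.

By \cite[Theorem 2.2]{DX}, whose proof also covers the compact case, the $M_j$ have uniformly Euclidean volume growth. We also have, as in \cite[Section 3]{DX},
$$\int_{M_j}|X|^2u_j^2\r\le16\int_{M_j}|\na u_j|^2\r+4n\le8+4n.$$
So no mass is lost at infinity.

Next, $\Delta u_j^2\ge-(1+|X|^2/8)u_j^2$, and $H$ is locally bounded by \eqref{shr}. The mean value inequality \cite{MS} therefore bounds $u_j$ locally, uniformly in $j$. In a fixed ball, the part of $M_j$ within distance $\delta$ of $\mathcal S$ has volume at most $C\delta$ for large $j$. So no mass is lost on $\mathcal S$ either. It follows that
\begin{equation}\label{limit}
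\int_Vu^2\r=1,\qquad\int_V|\na u|^2\r\le\tfrac12,
\end{equation}
and that $u$ is orthogonal to the constants and the linear functions.

\emph{Step 2: the traces agree.} Take a point where exactly two of the hypersurfaces cross. Choose local coordinates $(s,w)\in\R^{n-1}\times\R^2$ in which $V=\{w_1w_2=0\}$. Number the four half-sheets cyclically. Let $u^1,\dots,u^4$ be the traces of $u$ on $\{w=0\}$, and let $\eta_1,\eta_2,\eta_3=-\eta_1,\eta_4=-\eta_2$ be the conormals.

For a vector field $Y$ supported in this chart, the first variation formula gives
$$\int_{M_j}\big(u_j\operatorname{div}_{M_j}Y+\langle\na u_j,Y\rangle+u_j\langle H,Y\rangle\big)=0.$$
For large $j$ the region $\{|w|<\delta\}$ contributes $O(\delta^{1/2})$, so the identity passes to $u$ on $V$. The divergence theorem on each half-sheet then gives $\sum_iu^i\eta_i=0$. Since $\eta_1$ and $\eta_2$ are independent,
\begin{equation}\label{opp}
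u^1=u^3,\qquad u^2=u^4.
\end{equation}

Now we use embeddedness. Fix a small $\delta$ and let $j$ be large. For almost every $s$, the slice of $M_j$ by the disc $\{s\}\times\{|w|\le\delta\}$ is a compact embedded one-manifold with four boundary points, one near each half-sheet. Its two arcs are disjoint, so each joins neighboring half-sheets. By the coarea formula, the oscillation of $u_j$ along these arcs has integral in $s$ at most
$$C\int_{M_j\cap\{|w|\le\delta\}}|\na u_j|\le C\delta^{1/2}.$$
Let $j\to\infty$ and then $\delta\to0$. We find that almost everywhere
$$\min\big(|u^1-u^2|+|u^3-u^4|,\ |u^2-u^3|+|u^4-u^1|\big)=0.$$
Together with \eqref{opp}, this shows that all four traces agree.

\emph{Step 3: conclusion.} The points lying on three or more of the hypersurfaces form a finite union of submanifolds of dimension at most $n-2$. This set has zero capacity, and $u$ is locally bounded. Hence $u\in H^1(V)$.

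By \eqref{limit}, $Q_V(u)\le0$. Also $Q_V(1,u)=0$ and $Q_V(1)<0$. So $Q_V\le0$ on the two-dimensional span of $1$ and $u$. This span is orthogonal to the linear functions in $L^2(V,\r)$, which contradicts Lemma \ref{union}. \qed

\end{document}
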